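# Uniform geometry of Hamming cubes: Hilbert's fifth problem in infinite dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the uniform version of Hilbert's fifth problem, studied by Enflo, has a negative answer, even for commutative groups modeled on Hilbert space. The group of integer-valued functions in $L_p$ is uniformly homeomorphic to $L_p$, although it has no nontrivial one-parameter subgroups. Hilbert space also carries uniformly continuous group structures with small subgroups. Moreover, the measure algebra, a group of exponent two, is locally uniformly homeomorphic to Hilbert space.

The proof adapts to measurable Hamming cubes the absorption and swindle argument of Domat, Hoganson and Lyman for infinite Hamming graphs. Along the way we construct a uniformly continuous logarithm for measurable circle-valued functions.

## 1 Introduction

A topological group that is locally homeomorphic to $\mathbb R^n$ is a Lie group. This fails for groups homeomorphic to Hilbert space, and around 1970 Enflo [E3] began to study what happens when the homeomorphism is uniform; see also [BL, Chapter 17].

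Write $X\approx Y$ if there is a bijection $X\to Y$ that is uniformly continuous in both directions. A group $G$ with a bi-invariant metric is *uniformly modeled* on a Banach space $E$ if $G\approx E$. It is *locally uniformly modeled* on $E$ if this holds for some neighborhoods of the identity and of $0$. In such a chart the group operations are uniformly continuous.

The uniform version of Hilbert's fifth problem asks whether this forces any Lie structure. Must a commutative group uniformly modeled on a Banach space be a Banach space? Must a locally uniformly modeled group at least have one-parameter subgroups, or be free of small subgroups? We answer these questions negatively.

Fix a standard atomless probability space $(\Omega,\mu)$ and a separable infinite-dimensional real Hilbert space $\mathcal H$. Let $L_p(\mathbb Z)$ be the closed subgroup of integer-valued functions in $L_p=L_p(\Omega)$. For a compact metric space $X$, the *measurable Hamming cube* $L_0(X)$ is the space of measurable maps $\Omega\to X$, modulo null sets, with the metric
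$$d(f,f')=\int d_X(f,f')\,d\mu.$$
The cube $M=L_0(\mathbb Z/2\mathbb Z)$ is the measure algebra of $\Omega$ under symmetric difference.

**Theorem A.** *Let $C$ be a nontrivial metrizable profinite group.*

1. *For $1\le p<\infty$, we have $L_p(\mathbb Z)\approx L_p$. In particular, $L_2(\mathbb Z)$ is uniformly modeled on $\mathcal H$.*
2. *The group $\mathcal H\times L_0(C)$ is uniformly modeled on $\mathcal H$.*
3. *The group $L_0(C)$ is locally uniformly modeled on $\mathcal H$.*

To our knowledge, these are the first groups uniformly modeled on a Banach space that are commutative without being vector spaces, or that have small subgroups.

**Corollary B.** *There are Polish groups with bi-invariant metrics of each of the following kinds.*

1. *Commutative, uniformly modeled on $\mathcal H$, with no nontrivial local one-parameter subgroup, and with elements arbitrarily near the identity that have no square root.*
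2. *Uniformly modeled on $\mathcal H$, with a copy of any prescribed metrizable profinite group in every identity neighborhood. In particular, such a group need not be commutative.*
3. *Locally uniformly modeled on $\mathcal H$, and of exponent two.*

*Proof.* For (1), take $L_2(\mathbb Z)$. An element of a local one-parameter subgroup is divisible by every positive integer, so it is zero. The indicator of a small set of positive measure is not divisible by $2$. For (2), take $\mathcal H\times L_0(C)$, and consider the functions that are constant on a small set and trivial off it. For (3), take $M$. ∎

Theorem A rests on the fact that the uniform type of a measurable Hamming cube hardly depends on its alphabet. Write $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem C.** *If $X$ is the circle $\mathbb T$, or a totally disconnected compact metric space with at least two points, then $L_0(X)\approx M$.*

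### 1.1 A guiding example

Put $K=L_0(\mathbb T)$. The kernel of the doubling map $K\to K$ is a copy of $M$. If we could divide by two in a uniformly continuous way, we would obtain $K\approx M\times K$. The circle alphabet would then absorb a binary one.

The obvious attempt is to cut the circle at $1/2$, lift $\theta\in K$ to a real function, and divide the lift by two. This is discontinuous at every $\theta$ that equals $1/2$ on a set of positive measure.

We therefore soften the cut. Take continuous functions $\phi_\pm\colon\mathbb T\to\mathbb R$ that are correct lifts outside two disjoint arcs, one on each side of $1/2$. Use $\phi_+$ on a set $S\subset\Omega$ and $\phi_-$ on its complement. If $S$ splits the errors evenly, what remains to be lifted is smaller than $\theta$ by a definite factor, and we can repeat.

The difficulty is to choose $S$ uniformly continuously. No compact family of sets can bisect all functions. Indeed, if $f\mapsto S(f)$ were continuous on the unit ball of $L_2$ with values in such a family, Schauder's theorem would give an $f$ equal to $1$ on $S(f)$ and $-1$ off it. We take $S$ to be a Gaussian half-space, and choose its normal vector using a Lipschitz retraction of the Hilbert ball onto its sphere.

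### 1.2 History and motivation

Bessaga and Pełczyński [BP] proved that the cubes $L_0(X)$, for $X$ with at least two points, are homeomorphic to $\mathcal H$. So the purely topological form of Hilbert's problem fails in infinite dimensions. Enflo obtained positive results under further hypotheses on the group or its multiplication [E2, E3]; see also [PW]. For the connection with minimal metrics on Polish groups, see [Ro, Section 13].

The closest earlier examples that we know are linear. The Mazur map shows that $\ell_p$, for $0<p<1$, is locally uniformly modeled on $\mathcal H$, though it is not a Banach space. There are also nonisomorphic Banach spaces that are uniformly homeomorphic [AL, Ri, K], and a recent preprint gives separable ones that are Lipschitz equivalent [O]. All of these groups are vector spaces.

On the rigid side, Enflo proved that a Banach space uniformly homeomorphic to $\mathcal H$ is isomorphic to $\mathcal H$ [E3]. By Theorem A, this fails for closed subgroups of $\mathcal H$.

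#### 1.2.1 Connections to Hamming graphs

Domat, Hoganson and Lyman [DHL, Section 4.2] showed that the infinite Hamming graphs over finite alphabets are all bi-Lipschitz equivalent. They first absorb one finite factor by a bijection. They then do this in infinitely many coordinates at once, and the swindle erases the difference between alphabets.

Our proof of Theorem C follows this plan. Their absorption comes from infinite valence, while ours comes from the infinite dimension of Hilbert space.

#### 1.2.2 Connections to Banach space theory

Splitting a space along a nonlinear section of a quotient map is the method of [AL] and [K]. We apply it to a quotient by a subgroup that is not a subspace. The local statement uses Pełczyński's decomposition method [P].

Our charts are not claimed to be Lipschitz, and we do not settle the following question.

**Question 1.** Is $L_1(\mathbb Z)$ bi-Lipschitz equivalent to $L_1$?

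### 1.3 Organization and outline

Section 2 collects background. In Section 3 we choose bisecting sets, and in Section 4 we use them to construct the logarithm. Section 5 carries out the absorption and the swindle, proving Theorem C and the global parts of Theorem A. Section 6 treats the local case. In Section 7 we give two limitations on possible improvements.

## 2 Background

### 2.1 Uniform equivalence

Countable products carry the product uniformity. A map into a product is uniformly continuous exactly when its coordinates are. Hence a countable product of uniform homeomorphisms is a uniform homeomorphism.

For pointed metric spaces, write $X\sim Y$ if some neighborhoods of the basepoints are uniformly homeomorphic by a map matching the basepoints. This is an equivalence relation, and it respects finite products. Groups are pointed at the identity. Since translations are isometries, $G\approx G'$ implies $G\sim G'$.

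### 2.2 Measurable Hamming cubes

The space $L_0(X)$ is complete and separable. If $X$ is a compact group, we give it a bi-invariant metric. Then $L_0(X)$ is a Polish group whose metric is bi-invariant.

**Lemma 2.1.** *Let $X,Y,X_1,X_2,\dots$ be compact metric spaces.*

1. *If $X$ and $Y$ are homeomorphic, then $L_0(X)\approx L_0(Y)$.*
2. *$L_0(\prod_n X_n)\approx\prod_n L_0(X_n)$.*
3. *$L_0(X)\approx L_0(X)^{\mathbb N}$.*

*Proof.* Given a continuous $\phi\colon X\to Y$ and $\varepsilon>0$, there is a constant $c$ with $d(\phi x,\phi x')\le\varepsilon+c\,d(x,x')$ for all $x,x'$. Integrating this for a homeomorphism and its inverse proves (1).

For (2), rescale so that the $X_n$ have diameter at most $1$, and use the metric $\sum_n2^{-n}d_n$ on both sides. For (3), partition $\Omega$ into sets of measure $2^{-n}$, each of which is a rescaled copy of $\Omega$. ∎

For $t\in\mathbb T$, let $|t|$ be its distance to $0$. For $\theta\in K=L_0(\mathbb T)$, let $\|\theta\|_p$ be the $L_p$-norm of $|\theta|$. We write $\bar f\in K$ for the reduction modulo $1$ of a real function $f$, so that $\|\bar f\|_p\le\|f\|_p$.

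We will repeatedly use the inequalities
$$\|f\|_1\le\|f\|_p\le\|f\|_1^{1/p}\qquad\text{when } |f|\le1. \tag{2.1}$$
In particular, all the $L_p$-metrics, $1\le p<\infty$, are uniformly equivalent on $K$, and likewise on $M$.

### 2.3 Hilbert space and Gaussian variables

We need two classical results.

**Theorem 2.2** (Nowak [N], Benyamini–Sternfeld [BS]). *The unit sphere of an infinite-dimensional Hilbert space is a Lipschitz retract of its closed unit ball.*

Extending by $x\mapsto x/\|x\|$ outside the ball gives a Lipschitz retraction of the whole space onto the sphere.

All standard atomless probability spaces are isomorphic. We may therefore fix a linear isometry $g\colon\mathcal H\to L_2$ whose image consists of centered Gaussian variables and generates the $\sigma$-algebra of $\Omega$. Let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials.

**Theorem 2.3** (Wiener–Itô; see [J, Chapters 2–4]). *There is a linear isometry $f\mapsto(f_k)_{k\ge0}$ from $L_2$ into $\bigoplus_{k\ge0}\mathcal H^{\otimes k}$ that sends $h_k(g\xi)$ to $\xi^{\otimes k}$ for every unit vector $\xi$.*

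Recall also that $\|g\xi\|_4=3^{1/4}\|\xi\|$. For unit vectors $\xi,\xi'$ at angle $\alpha$, rotation invariance gives
$$\mu\big(\{g\xi>0\}\mathbin{\triangle}\{g\xi'>0\}\big)=\alpha/\pi\le\tfrac12\|\xi-\xi'\|. \tag{2.2}$$

## 3 Bisecting sets

We first select a unit vector on which a given operator is small. The proof is the usual greedy balancing of vectors, with the choice of signs replaced by Theorem 2.2.

**Lemma 3.1.** *Let $\mathcal H'$ be a Hilbert space and let $\varepsilon>0$. There is a Lipschitz map $A\mapsto\xi(A)$, from the unit ball of the Hilbert–Schmidt operators $\mathcal H\to\mathcal H'$ to the unit sphere of $\mathcal H$, such that $\|A\xi(A)\|\le\varepsilon$.*

*Proof.* Choose an integer $N\ge3/\varepsilon^2$. Write $\mathcal H=\mathcal H_1\oplus\dots\oplus\mathcal H_N$ with each summand infinite-dimensional, and let $P_j$ be the projection to $\mathcal H_j$. Let $r_j$ be a Lipschitz retraction of $\mathcal H_j$ onto its sphere that is radial outside the unit ball. For every $y\in\mathcal H_j$,
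$$\langle y,-r_j(Ny)\rangle\le1/N. \tag{3.1}$$
Indeed, the left side is negative if $\|y\|\ge1/N$, and it is at most $\|y\|$ in any case.

Given $A$, put $\sigma_0=0$ and define
$$\xi_j=-r_j\big(NP_jA^*A\sigma_{j-1}\big),\qquad \sigma_j=\sigma_{j-1}+\xi_j\qquad(1\le j\le N).$$
The vectors $\xi_j$ are orthonormal. By induction on $j$, each is a Lipschitz function of $A$. By (3.1),
$$\|A\sigma_j\|^2=\|A\sigma_{j-1}\|^2+\|A\xi_j\|^2+2\langle P_jA^*A\sigma_{j-1},\xi_j\rangle\le\|A\sigma_{j-1}\|^2+\|A\xi_j\|^2+\frac2N.$$
Summing over $j$ gives $\|A\sigma_N\|^2\le\|A\|_{HS}^2+2\le3$. Take $\xi(A)=\sigma_N/\sqrt N$. ∎

We regard elements of $M$ as subsets of $\Omega$.

**Proposition 3.2.** *For every $\varepsilon>0$, there is a Lipschitz map $S_\varepsilon$ from the unit ball of $L_2$ to $M$ such that*
$$\left|\int_{S_\varepsilon(f)}f\,d\mu-\int_{\Omega\setminus S_\varepsilon(f)}f\,d\mu\right|\le\varepsilon.$$

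*Proof.* For $k\ge1$, regard the tensor $f_k$ of Theorem 2.3 as a Hilbert–Schmidt operator $\mathcal H\to\mathcal H^{\otimes(k-1)}$, by the formula $\langle f_k\xi,\zeta\rangle=\langle f_k,\xi\otimes\zeta\rangle$. Define
$$A_f\colon\mathcal H\to\bigoplus_{k\ge1}\mathcal H^{\otimes(k-1)},\qquad A_f\xi=(f_k\xi)_{k\ge1}.$$
The map $f\mapsto A_f$ is linear, and $\|A_f\|_{HS}\le\|f\|_2$.

Let $\xi=\xi(A_f)$ be given by Lemma 3.1, and put $S_\varepsilon(f)=\{g\xi>0\}$. By (2.2), this set is a Lipschitz function of $f$.

The sign function has Gaussian mean zero and norm one. Its Hermite expansion is therefore $\sum_{k\ge1}a_kh_k$ with $\sum a_k^2=1$. Hence
$$\left|\int f\,\operatorname{sign}(g\xi)\,d\mu\right|=\left|\sum_{k\ge1}a_k\big\langle f_k\xi,\xi^{\otimes(k-1)}\big\rangle\right|\le\|A_f\xi\|\le\varepsilon.\qquad∎$$

## 4 The logarithm

We begin by lifting a circle-valued function up to a smaller error.

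**Lemma 4.1.** *For every $\varepsilon>0$, there is a uniformly continuous map $\ell_\varepsilon\colon K\to L_1$ such that, for all $\theta\in K$,*
$$|\ell_\varepsilon(\theta)|\le\tfrac12,\qquad\|\ell_\varepsilon(\theta)\|_1\le\tfrac32\|\theta\|_1,\qquad\big\|\theta-\overline{\ell_\varepsilon(\theta)}\big\|_1\le\tfrac34\|\theta\|_1+\tfrac\varepsilon2.$$

*Proof.* Represent $\mathbb T$ by $[-\frac12,\frac12]$ with its endpoints identified, and put
$$\phi_+(t)=\begin{cases}t,&-\frac12\le t\le\frac13,\\ 2-5t,&\frac13\le t\le\frac12,\end{cases}\qquad\phi_-(t)=-\phi_+(-t).$$
These are $5$-Lipschitz functions $\mathbb T\to[-\frac12,\frac12]$, and $|\phi_\pm(t)|\le\frac32|t|$.

Let $e_\pm(t)$ be the distance in $\mathbb T$ from $t$ to the class of $\phi_\pm(t)$. The functions $e_\pm$ are Lipschitz and at most $\frac12$. They vanish outside the disjoint arcs $(\frac13,\frac12)$ and $(-\frac12,-\frac13)$, respectively. Therefore
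$$e_+(t)+e_-(t)\le\tfrac32|t|.$$

Given $\theta$, put $f=e_+(\theta)-e_-(\theta)$ and $S=S_\varepsilon(f)$. Define $\ell_\varepsilon(\theta)$ to be $\phi_+(\theta)$ on $S$ and $\phi_-(\theta)$ off $S$. The first two bounds are immediate. For the third,
$$
\begin{aligned}
\big\|\theta-\overline{\ell_\varepsilon(\theta)}\big\|_1
&=\int_Se_+(\theta)+\int_{\Omega\setminus S}e_-(\theta)\\
&=\frac12\int\big(e_+(\theta)+e_-(\theta)\big)+\frac12\left(\int_Sf-\int_{\Omega\setminus S}f\right)
\le\frac34\|\theta\|_1+\frac\varepsilon2.
\end{aligned}
$$

By (2.1) and Proposition 3.2, the set $S$ depends uniformly continuously on $\theta$. If $S'$ is the set associated with $\theta'$, then
$$\|\ell_\varepsilon(\theta)-\ell_\varepsilon(\theta')\|_1\le5\|\theta-\theta'\|_1+\mu(S\mathbin{\triangle}S').$$
Thus $\ell_\varepsilon$ is uniformly continuous. ∎

We remove the error by iteration, as in the proof of the open mapping theorem.

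**Theorem 4.2.** *There is a map $\operatorname{Log}\colon K\to\bigcap_{p<\infty}L_p$ such that*
$$\overline{\operatorname{Log}\theta}=\theta\qquad\text{and}\qquad\|\operatorname{Log}\theta\|_1\le12,$$
*and which is uniformly continuous into $L_p$ for every $1\le p<\infty$.*

*Proof.* Let $\lambda=7/8$ and $\varepsilon_k=\lambda^k/4$. Starting from $\theta_0=\theta$, define
$$u_k=\ell_{\varepsilon_k}(\theta_k),\qquad\theta_{k+1}=\theta_k-\overline{u_k}.$$
By Lemma 4.1 and induction, $\|\theta_k\|_1\le\lambda^k$. Consequently $\|u_k\|_1\le\frac32\lambda^k$, and (2.1) gives $\|u_k\|_p\le(\frac32\lambda^k)^{1/p}$.

Each $u_k$ is a uniformly continuous function of $\theta$ into $L_1$, and hence into $L_p$ by (2.1). The series $\operatorname{Log}\theta=\sum_{k\ge0}u_k$ converges in $L_p$, uniformly in $\theta$. Its sum is therefore uniformly continuous, and has $L_1$-norm at most $\frac32\sum_k\lambda^k=12$.

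Finally, $u_0+\dots+u_{k-1}$ reduces to $\theta-\theta_k$, which tends to $\theta$. ∎

**Corollary 4.3.** *For $1\le p<\infty$, we have $L_p\approx L_p(\mathbb Z)\times K$.*

*Proof.* The maps $f\mapsto(f-\operatorname{Log}\bar f,\ \bar f)$ and $(z,\theta)\mapsto z+\operatorname{Log}\theta$ are uniformly continuous and mutually inverse. ∎

## 5 Changing the alphabet

### 5.1 Absorption

For $N\ge2$, let $M_N\le K$ be the subgroup of functions with values in $\frac1N\mathbb Z/\mathbb Z$. It is a measurable Hamming cube over $N$ letters.

**Lemma 5.1.** *There is a uniform homeomorphism $\alpha_N\colon M_N\times K\to K$ such that every set $\alpha_N(\{a\}\times K)$ has $L_1$-diameter at most $24/N$.*

*Proof.* Define
$$\alpha_N(a,\eta)=a+\overline{\tfrac1N\operatorname{Log}\eta}.$$
Multiplying this by $N$ recovers $\eta$. The inverse is therefore
$$\theta\mapsto\Big(\theta-\overline{\tfrac1N\operatorname{Log}(N\theta)},\ N\theta\Big),$$
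whose first coordinate is killed by $N$ and so lies in $M_N$. Both maps are uniformly continuous. The diameter bound follows from $\|\operatorname{Log}\eta\|_1\le12$. ∎

### 5.2 The swindle

We now split off infinitely many finite alphabets. We let their sizes grow fast enough that nothing remains in the limit.

*Proof of Theorem C.* First suppose that $X$ is totally disconnected. By Lemma 2.1,
$$L_0(X)\approx L_0(X)^{\mathbb N}\approx L_0(X^{\mathbb N}).$$
The space $X^{\mathbb N}$ is a Cantor set, so this uniform type does not depend on $X$. In particular, $L_0(X)\approx M$.

Now consider the circle. Let $\beta_0$ be the identity of $K$. Inductively define uniform homeomorphisms
$$\beta_n\colon M_{N_1}\times\dots\times M_{N_n}\times K\to K$$
by
$$\beta_n(a_1,\dots,a_n,\eta)=\beta_{n-1}\big(a_1,\dots,a_{n-1},\alpha_{N_n}(a_n,\eta)\big).$$
Since $\beta_{n-1}$ is uniformly continuous, Lemma 5.1 lets us choose $N_n$ so large that all the sets
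$$F(a_1,\dots,a_n)=\{\beta_n(a_1,\dots,a_n,\eta):\eta\in K\}$$
have diameter at most $2^{-n}$. For each $n$ these sets are closed and nonempty, and they partition $K$. They also satisfy $F(a_1,\dots,a_{n+1})\subset F(a_1,\dots,a_n)$.

By completeness, each sequence $a=(a_n)$ determines a single point $\beta(a)\in\bigcap_nF(a_1,\dots,a_n)$. Each point of $K$ arises from exactly one sequence. Thus
$$\beta\colon\prod_nM_{N_n}\to K$$
is a bijection.

The map $\beta$ is the uniform limit of the uniformly continuous maps $a\mapsto\beta_n(a_1,\dots,a_n,0)$. The $n$th coordinate of $\beta^{-1}$ is the $n$th coordinate of $\beta_n^{-1}$, so it is uniformly continuous. Hence $\beta$ is a uniform homeomorphism. By Lemma 2.1 and the totally disconnected case,
$$K\approx\prod_nM_{N_n}\approx L_0\Big(\prod_n\mathbb Z/N_n\mathbb Z\Big)\approx M.\qquad∎$$

### 5.3 Assembling the pieces

*Proof of Theorem A(1) and (2).* The integers also absorb a binary alphabet, by the Lipschitz bijection $z\mapsto(\lfloor z/2\rfloor,\ z\bmod2)$. Its inverse $(z,a)\mapsto2z+a$ is Lipschitz as well. Applying these maps pointwise gives
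$$L_p(\mathbb Z)\approx L_p(\mathbb Z)\times M.$$
Together with Corollary 4.3 and Theorem C, this yields
$$L_p\approx L_p(\mathbb Z)\times K\approx L_p(\mathbb Z)\times M\approx L_p(\mathbb Z),$$
which proves (1).

Taking $p=2$ in the same chain gives
$$\mathcal H\approx\mathcal H\times M. \tag{5.1}$$
Since $L_0(C)\approx M$ by Theorem C, this proves (2). ∎

## 6 The local case

By (5.1), $K\approx M$ is a uniform factor of Hilbert space. We show that the converse holds near the identity. In this section $K$ carries the $L_2$-metric.

Let $g^*\colon L_2\to\mathcal H$ be the adjoint of $g$. Define
$$m\colon K\to\mathcal H,\qquad m(\theta)=g^*\Big(\tfrac1{2\pi}\sin2\pi\theta\Big).$$
This map is $1$-Lipschitz, and $m(0)=0$. Let $Y=m^{-1}(0)$, pointed at $0$.

**Lemma 6.1.** *We have $K\sim\mathcal H\times Y$.*

*Proof.* Put $\delta=1/100$. For $\|\theta\|_2\le\delta$, consider the map
$$\Psi_\theta(\xi)=\xi+m\big(\theta-\overline{g\xi}\big)$$
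on the closed ball $B\subset\mathcal H$ of radius $2\delta$. We claim that it is a contraction.

Let $\xi$ and $\xi+h$ lie in $B$. For $0\le t\le1$, put $\theta_t=\theta-\overline{g(\xi+th)}$, so that $\|\theta_t\|_2\le3\delta$. Since $h=g^*gh$, the fundamental theorem of calculus, applied pointwise on $\Omega$, gives
$$\Psi_\theta(\xi+h)-\Psi_\theta(\xi)=g^*(w\cdot gh),\qquad w=\int_0^1(1-\cos2\pi\theta_t)\,dt.$$
From $1-\cos x\le|x|$ we get $\|w\|_2\le6\pi\delta$. For any unit vector $\zeta$, Hölder's inequality then gives
$$|\langle g^*(w\cdot gh),\zeta\rangle|\le\|w\|_2\,\|gh\|_4\,\|g\zeta\|_4\le6\sqrt3\,\pi\delta\,\|h\|\le\tfrac12\|h\|.$$
So $\Psi_\theta$ is $\frac12$-Lipschitz. Since $\|\Psi_\theta(0)\|\le\delta$, it maps $B$ into itself.

Let $\xi(\theta)$ be its unique fixed point. Equivalently, $\xi(\theta)$ is the unique $\xi\in B$ for which $\theta-\overline{g\xi}\in Y$. As $m$ is $1$-Lipschitz, $\theta\mapsto\xi(\theta)$ is $2$-Lipschitz. Also $\xi(0)=0$. Thus
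$$\theta\mapsto\Big(\xi(\theta),\ \theta-\overline{g\xi(\theta)}\Big)$$
is a pointed Lipschitz map from the $\delta$-ball of $K$ to $\mathcal H\times Y$. It has the Lipschitz left inverse $(\xi,y)\mapsto y+\overline{g\xi}$.

By uniqueness of the fixed point, its image contains every $(\xi,y)$ with $\|\xi\|+\|y\|_2\le\delta$. It is therefore a bi-Lipschitz equivalence between neighborhoods of the basepoints. ∎

*Proof of Theorem A(3).* By Theorem C, Lemma 6.1, the isomorphism $\mathcal H\cong\mathcal H\times\mathcal H$, and (5.1),
$$L_0(C)\sim K\sim\mathcal H\times Y\sim\mathcal H\times\mathcal H\times Y\sim\mathcal H\times K\sim\mathcal H.\qquad∎$$

## 7 Looking towards Lipschitz charts

We close with two ways in which Theorem A cannot be improved. First, for $p>1$ the charts in part (1) cannot be bi-Lipschitz, even locally.

**Lemma 7.1.** *If $p>1$, every Lipschitz path in $L_p(\mathbb Z)$ is constant.*

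*Proof.* Integer-valued functions satisfy $\|f\|_1\le\|f\|_p^p$. An $L$-Lipschitz path $\gamma$ therefore satisfies $\|\gamma(t)-\gamma(s)\|_1\le L^p|t-s|^p$. Divide $[s,t]$ into $n$ equal parts, apply this to each, and let $n\to\infty$. ∎

Second, the example of exponent two is necessarily local. The following is an instance of Enflo's cube argument [E1].

**Lemma 7.2.** *No group of exponent two is uniformly modeled on $\mathcal H$.*

*Proof.* Suppose that $F\colon G\to\mathcal H$ is a uniform homeomorphism and that $G$ has exponent two. Choose $\delta,\eta>0$ so that
$$\|Fx-Fy\|\le\eta\ \Longrightarrow\ d(x,y)\le\delta\ \Longrightarrow\ \|Fx-Fy\|\le1.$$
Subdividing segments in $\mathcal H$ shows that the $\delta$-ball generates $G$. The corresponding word length satisfies
$$\eta(|x-y|-1)\le\|Fx-Fy\|\le|x-y|.$$

Write a nonzero $x$ as a sum $x_1+\dots+x_n$ of $n=|x|$ generators. Map $\{0,1\}^n$ into $\mathcal H$ by $(\varepsilon_i)\mapsto F(\sum\varepsilon_ix_i)$. The edges of this cube have length at most $1$. Opposite vertices differ by $x$ in $G$, so the diagonals have length at least $\eta(n-1)$.

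For any such cube in Hilbert space, the sum of the squares of the $2^{n-1}$ diagonals is at most the sum of the squares of the $n2^{n-1}$ edges [E1]. Hence $\eta^2(n-1)^2\le n$. The word length is therefore bounded, and so is $\mathcal H$, a contradiction. ∎

The argument of Lemma 7.1 says nothing when $p=1$, where $L_1(\mathbb Z)$ is a geodesic space. On the other hand, the Lipschitz constants of our bisecting maps grow as $\varepsilon\to0$, so our construction gives only uniform continuity. This leaves the question from the introduction.

**Question 1.** Is $L_1(\mathbb Z)$ bi-Lipschitz equivalent to $L_1$?
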